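# Every simply connected domain of finite area generates a compact curve shortening flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourni and Reiris constructed a compact curve shortening flow coming out of a noncompact curve that bounds finite area and ends in a monotone graphical cusp. We remove every hypothesis on the shape and regularity of the curve, and we prove uniqueness. Each simply connected planar domain of finite area $A$ generates a unique flow of smooth embedded closed curves on $(0,A/2\pi)$, which depends continuously on the domain. The main tool is a delayed regularity theorem. If two closed curves bound an annulus of area $\varepsilon$, then either one controls the other in $C^\infty$ after time $\varepsilon/\pi$, and this time is sharp. We also show that the level set flow of any compact connected planar set instantly has smooth boundary.

## 1. Introduction

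A *closed flow* is a smooth family of embedded closed curves $\Gamma_t=\gamma(S^1,t)\subset\mathbb R^2$ with $\partial_t\gamma=\vec\kappa$, continued up to its extinction time. We write $\Gamma_t=\partial\Omega_t$, where $\Omega_t$ is the bounded open region enclosed. A *domain* is a nonempty connected open set, and $|E|$ denotes area.

### Previous results

Closed flows coming out of noncompact curves were first described by Ilmanen [Il, Example 7.3]. Peachey [Pe] constructed one from a particular cusp.

The most general planar result I know of is that of Bourni and Reiris [BR]. They take a smooth curve $\Gamma_0$ in a half-strip that bounds a region of finite area $A$. Outside a compact set, $\Gamma_0$ must consist of two graphs $u^-<0<u^+$ tending monotonically to zero, with $(u^\pm)'\to0$. They construct a closed flow on $(0,A/2\pi)$ that lies in any given $\varepsilon$-neighbourhood of $\Gamma_0$ for small $t$. They do not address uniqueness. Bourni, Burns and Flook [BBF] recently extended the construction to three families of rotationally symmetric hypersurfaces, again with monotone graphical ends. These flows differ from the noncompact solutions of Chou and Zhu [CZ].

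For rough but compact data, Lauer [La] proved that the level set flow of a compact, connected, *locally connected* set instantly has smooth boundary. Lam and Lauer [LL] treated the topologist's sine curve, which is not locally connected.

Sobnack and Topping [ST1] proposed the following principle: if two evolving curves bound a region of area $\varepsilon$, then the regularity of one should control that of the other from time $\varepsilon/\pi$ on. They proved explicit estimates of this kind for graphical flows, and related estimates for curves with radial ends [ST2].

### New results

**Theorem A.** *Let $\Omega\subset\mathbb R^2$ be any simply connected domain with $A=|\Omega|<\infty$. There is exactly one closed flow $\Gamma_t=\partial\Omega_t$, $0<t<A/2\pi$, such that*

* *(a) each compact subset of $\Omega$ lies in $\Omega_t$ for all small $t$;*
* *(b) $|\Omega_t|\to A$ as $t\to0$.*

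*It has the following properties.*

1. *$|\Omega_t\triangle\Omega|\to0$ as $t\to0$, and $\Gamma_t$ shrinks to a round point as $t\to A/2\pi$.*
2. *Every point of $\Gamma_t$ is within distance $\sqrt{2t}$ of $\partial\Omega$.*
3. *Suppose that near $p\in\partial\Omega$ the set $\Omega$ is one side of a smooth arc. Then near $p$, for small $t$, the curve $\Gamma_t$ is a single graph converging smoothly to that arc.*
4. *Let $\Omega^{(n)}$ be simply connected domains with $|\Omega^{(n)}|\to A$, and suppose each compact subset of $\Omega$ lies in $\Omega^{(n)}$ for large $n$. Then their flows converge smoothly to $\Gamma_t$ on compact subintervals of $(0,A/2\pi)$.*

The domain may spiral or oscillate arbitrarily and may have infinitely many cusps at infinity. Its boundary may have positive area or fail to be locally connected. The theorem of [BR] is a special case. By (4), their approximating flows converge to our flow without passing to a subsequence.

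For smooth curves we obtain a complete characterization. Say that $\Gamma_t\to\Gamma_0$ *locally smoothly* if $\Gamma_t$ avoids each compact subset of $\mathbb R^2\setminus\Gamma_0$ for small $t$, and near each point of $\Gamma_0$ it is a single graph converging smoothly to $\Gamma_0$.

**Theorem B.** *Let $\Gamma_0$ be a smooth properly embedded copy of $\mathbb R$ in the plane. A closed flow converging locally smoothly to $\Gamma_0$ as $t\to0$ exists if and only if one component of $\mathbb R^2\setminus\Gamma_0$ has finite area. It is then unique.*

Both theorems rest on the Sobnack–Topping principle for arbitrary closed curves. Let $\Sigma_0$ be a smooth Jordan curve enclosing area $A_\Sigma$, and let $\varepsilon>0$. Consider the smooth Jordan curves that are disjoint from $\Sigma_0$ and bound with it an annulus of area at most $\varepsilon$. Let $\mathcal N^+(\Sigma_0,\varepsilon)$ consist of those outside $\Sigma_0$, and $\mathcal N^-(\Sigma_0,\varepsilon)$ of those inside. Put
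$$T^+=\frac{A_\Sigma}{2\pi},\qquad T^-=\frac{A_\Sigma-\varepsilon}{2\pi}.$$
The flows of $\Sigma_0$ and of any $\Gamma_0\in\mathcal N^\pm$ both exist on $[0,T^\pm)$.

**Theorem C.** *For each compact $J\subset(\varepsilon/\pi,T^\pm)$, the family*
$$\{\Gamma_t:\ \Gamma_0\in\mathcal N^\pm(\Sigma_0,\varepsilon),\ t\in J\}$$
*is precompact in the space of smooth embedded closed curves with the $C^\infty$ topology. In particular, the length, the chord-arc constant, the curvature and each of its derivatives are bounded in terms of $\Sigma_0,\varepsilon,J$ alone. The threshold $\varepsilon/\pi$ cannot in general be lowered.*

Unlike those of [ST1], these bounds come from a compactness argument and are not explicit.

Finally, we remove local connectedness from Lauer's theorem. Let $K\subset\mathbb R^2$ be compact and connected. The bounded components $O_i$ of its complement are simply connected, so Theorem A gives flows $(O_i)_t$. Put $\hat K=K\cup\bigcup_iO_i$ and $\hat T=|\hat K|/2\pi$.

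**Theorem D.** *The level set flow $K_t$ is empty for $t>\hat T$. There is a closed flow $\partial G_t$ such that*
$$K_t=\overline{G_t}\setminus\bigcup_{i:\,|O_i|>2\pi t}(O_i)_t\qquad(0<t<\hat T).$$
*For these $t$, the set $K_t$ is a smooth closed curve if $|K|=0$ and there is exactly one $O_i$. Otherwise it is the closure of a smooth bounded domain.*

**Method.** We apply the maximum principle to an isoperimetric profile, an idea due to Hamilton [Ha] and developed by Andrews and Bryan [AB]. They use it to propagate isoperimetric control that holds initially. We instead use the barrier
$$c\sqrt a\,(a+\pi t-\varepsilon).$$
At $t=0$ it imposes no condition on regions of area $a\le\varepsilon$, but after time $\varepsilon/\pi$ it gives an isoperimetric inequality at all scales. This bounds the diameter of the curve and the number of times it crosses a strip. Lauer's length estimate then yields compactness.

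## 2. Results used

Write $P(E;D)$ for the perimeter of a measurable set $E$ relative to an open set $D$.

**(F1) Closed flows** [GH, Gra]. A smooth Jordan curve enclosing area $A$ has a unique closed flow on $[0,A/2\pi)$. It encloses area $A-2\pi t$ and shrinks to a round point. On compact time intervals it depends continuously, in $C^\infty$, on the initial curve. Disjoint curves remain disjoint, so nested regions remain nested and regions with disjoint closures remain disjoint. We regard the enclosed region as empty from the extinction time on.

**(F2) Sturm's theorem** [An]. Consider a closed flow and a fixed segment whose endpoints it avoids. The number of intersections is nonincreasing in time, and it drops strictly across any time of tangency.

**(F3) Lauer's length estimate** [La, Theorem 1.5 and Definition 2.1]. A *crossing* of an open strip $S$ by $\Gamma$ is a component of $\Gamma\cap S$ whose closure meets both boundary lines. Let $M_r(\Gamma)$ be the supremum of the number of crossings over all strips of width $r$. For all $\tau,d>0$ there are $r,C>0$ such that
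$$\operatorname{length}(\Gamma_\tau)\le C\,M_r(\Gamma_0)$$
for every closed flow defined on $[0,\tau]$ with $\operatorname{diam}\Gamma_0<d$.

**(F4) Regularity of isoperimetric sets** [GMT, Grü]. Let $D$ be a smooth bounded planar domain. Suppose $E\subset D$, with $0<|E|<|D|$, minimizes $P(\cdot\,;D)$ among $L^1$-nearby sets of the same area. After modification on a null set, $E$ is open and $\overline{\partial E\cap D}$ is a finite disjoint union of smooth embedded curves of total length $P(E;D)$. Each is either a closed curve in $D$, or an arc that meets $\partial D$ only at its endpoints and does so orthogonally.

**(F5) Relative isoperimetric inequalities.** Let $D_t$, $0\le t\le T$, be a smooth family of smooth bounded domains. There are $\lambda,a_0>0$, depending on the family, such that all $E\subset D_t$ satisfy
$$P(E;D_t)\ge\lambda\min(|E|,|D_t\setminus E|)^{1/2},\qquad P(E;D_t)\ge|E|^{1/2}\ \text{ if }|E|\le a_0 .$$
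The first inequality is classical. For the second, start from the half-plane Sobolev inequality $\sqrt{2\pi}\,\|u\|_2\le\int|Du|$. Nearly isometric charts and a partition of unity give $2\|u\|_2\le\int_{D_t}|Du|+C\|u\|_1$. Now take $u=\mathbf 1_E$.

## 3. A delayed isoperimetric inequality

Fix $\Sigma_0$, $\varepsilon$, a sign $\pm$, and $0<T<T^\pm$. For $\Gamma_0\in\mathcal N^\pm(\Sigma_0,\varepsilon)$ and $0\le t\le T$, define domains $U_t\subset D_t$ as follows.

* **Case $+$.** $U_t$ and $D_t$ are the regions enclosed by $\Sigma_t$ and $\Gamma_t$.
* **Case $-$.** Choose $R$ with $\Sigma_0\subset B_R(0)$. Let $C_t$ be the shrinking circle of radius $\sqrt{(R+3)^2+2(T-t)}$ about $0$. Then $U_t$ is the annulus between $\Sigma_t$ and $C_t$, and $D_t$ is the annulus between $\Gamma_t$ and $C_t$.

In both cases $\partial D_t$ moves by curve shortening flow, and $U_t$ does not depend on $\Gamma_0$. By (F1), $|D_t\setminus U_t|\le\varepsilon$ and $|U_t|\le|U_0|$.

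Call $E\subset D_t$ *minor* if $|E\cap U_t|\le\frac12|U_t|$.

**Proposition 1.** *There is $c=c(\Sigma_0,\varepsilon,T)>0$ such that, for all $t\in[0,T]$, every minor set $E\subset D_t$ satisfies*
$$P(E;D_t)\ge F(|E|,t),\qquad F(a,t):=c\sqrt a\,(a+\pi t-\varepsilon).$$

**Proof.** By (F5) applied to $U_t$, there is $\lambda>0$, independent of $\Gamma_0$, such that
$$P(E;D_t)\ge P(E;U_t)\ge\lambda|E\cap U_t|^{1/2}\quad\text{for minor }E.\tag{1}$$
Put $m=\min_{[0,T]}|U_t|$ and $b=|U_0|+\varepsilon+\pi T$. Write $h=a+\pi t-\varepsilon$. If $a$ is the area of a subset of $D_t$, then $a\le b$ and $h\le b$. Choose $c$ so small that, with $\delta=cb^{3/2}$,
$$cb<\min(1,\lambda),\qquad\delta<1,\qquad\delta^2/\lambda^2<\min(1,m/4).\tag{2}$$

Call $(E,t)$ *bad* if $E\subset D_t$ is minor, $a=|E|>0$, and $P(E;D_t)\le F(a,t)$. We assume that a bad pair exists and derive a contradiction.

*Step 1: there is a first bad time.* A bad set has positive relative perimeter, because $D_t$ is connected and $0<|E|<|D_t|$. Hence $h>0$. By (1) and (2),
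$$P(E;D_t)\le\delta,\qquad|E\cap U_t|\le\delta^2/\lambda^2<m/4.\tag{3}$$
No pair with $t=0$ is bad. Indeed, in that case $h=a-\varepsilon\le|E\cap U_0|$, so
$$P(E;D_0)\ge\lambda\sqrt h>cb\sqrt h\ge F(a,0).$$
Since $F\le cb\sqrt a<\sqrt a$, (F5) applied to $D_t$ shows that bad sets have area at least some $a_0>0$. This $a_0$ depends on $\Gamma_0$, but it does not enter the choice of $c$.

Let $t_0$ be the infimum of the bad times, and take bad pairs $(E_j,t_j)$ with $t_j\to t_0$. Transport $E_j$ to $D_{t_0}$ by diffeomorphisms tending smoothly to the identity. By BV compactness, a subsequence converges in $L^1$ to a set $E$. The bound $|E_j|\ge a_0$, (3) and lower semicontinuity of perimeter show that $(E,t_0)$ is bad. In particular $t_0>0$.

Write $D=D_{t_0}$ and $U=U_{t_0}$. A set $E'\subset D$ with $|E'\cap U|<\frac12|U|$ remains minor when transported to slightly earlier times, and those times are not bad. Letting $t\uparrow t_0$ gives
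$$P(E';D)\ge F(|E'|,t_0)\quad\text{whenever }|E'\cap U|<\tfrac12|U|.\tag{4}$$
Equality holds for $E$.

*Step 2: $E$ is bounded by circular arcs.* By (3) and (4), $E$ is an $L^1$-local minimizer of $P(\cdot\,;D)-F(|\cdot|,t_0)$. So (F4) applies. By the first variation formula, each boundary curve of $E$ in $D$ has constant curvature
$$k=F_a=c\sqrt a+\frac{ch}{2\sqrt a}>0$$
with respect to the normal pointing into $E$. The total curvature of these curves is
$$kP(E;D)=FF_a=c^2\left(ah+\tfrac12h^2\right)\le\tfrac32c^2b^2<2\pi,$$
so none is closed. They are therefore disjoint circular arcs $\alpha_1,\dots,\alpha_n$, with $n\ge1$, of radius $\rho=1/k$. They meet $\partial D$ orthogonally, and their lengths satisfy $\sum\ell_i\le\delta$.

*Step 3: each arc cuts off a minor disc.* In Case $+$, the arc $\alpha_i$ cuts $D$ into two topological discs. One of them is minor; call it $V_i$.

In Case $-$, the ring $N=\{R+1\le|x|\le R+2\}\subset U$ has distance at least $1$ from $\partial D$, so $\alpha_i$ misses it. Hence both ends of $\alpha_i$ lie on the same component of $\partial D$, and $\alpha_i$ cuts $D$ into a disc $V_i$ and an annulus. The ring $N$ is not contractible in $D$, so it lies in the annular piece. Since $|N|>1>\delta^2/\lambda^2$, that piece is not minor, by (1). Thus $V_i$ is minor.

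*Step 4: $E$ is the disjoint union of the $V_i$.* Put $W=\bigcup V_i$. By (1),
$$|W\cap U|\le\sum\ell_i^2/\lambda^2\le\delta^2/\lambda^2<m/4.$$
Because the arcs are disjoint, any two of the $V_i$ are nested, are disjoint, or together cover $D$. The last display excludes the third possibility. So $W$ is the disjoint union of the maximal $V_i$, and $D\setminus\overline W$ is connected.

The set $D\setminus\overline W$ misses $\partial E$ and contains more than half of $U$, so it is disjoint from $E$. Hence $E\subset W$. The function $F(\cdot,t_0)$ is strictly increasing on $[|E|,\infty)$. By (4),
$$P(W;D)\le P(E;D)=F(|E|,t_0)\le F(|W|,t_0)\le P(W;D).$$
Equality holds throughout. Thus every $V_i$ is maximal, and $E=V_1\sqcup\dots\sqcup V_n$.

*Step 5: the maximum principle.* Near $\alpha_i$, use polar coordinates $(r,\phi)$ about the centre of its circle, so that $V_i$ lies on the side $r<\rho$. Near the two ends of $\alpha_i$, the curve $\partial D_t$ is given by smooth graphs $\phi=\phi_i^\pm(r,t)$, with $\phi_i^-<\phi_i^+$. Orthogonality means that $\partial_r\phi_i^\pm=0$ at $(\rho,t_0)$. Where $\phi_r=0$, a graph $\phi(r,t)$ has curvature $r\phi_{rr}$ and normal velocity $r\phi_t$. So $\omega=\sum_i(\phi_i^+-\phi_i^-)$ satisfies
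$$\omega_r=0,\qquad\omega_t=\omega_{rr}\qquad\text{at }(\rho,t_0).$$

For $(r,t)$ near $(\rho,t_0)$, let $E(r,t)\subset D_t$ be the deformation of $E$ cut off by the concentric arcs of radius $r$. Its relative perimeter $L(r,t)$ and its area $a(r,t)$ satisfy $L=r\omega=a_r$. Hence, at $(\rho,t_0)$,
$$L_t=L_{rr},\qquad a_r=F,\qquad a_{rr}=\omega=kL.$$

Let $\kappa$ be the curvature of $\partial D$ with respect to the normal pointing into $D$. The disc $V_i$ has two right-angled corners, so Gauss–Bonnet gives $\int_{\partial V_i\cap\partial D}\kappa=\pi-k\ell_i$. Therefore
$$a_t=-\int_{\partial E\cap\partial D}\kappa=-n\pi+kL=a_{rr}-n\pi.$$

The function $Z=L-F(a,t)$ vanishes at $(\rho,t_0)$. It is nonnegative at nearby points with $t\le t_0$, by (3), (4) and the choice of $t_0$. So at $(\rho,t_0)$,
$$0\ge Z_t-Z_{rr}=n\pi F_a-F_t+F^2F_{aa}.$$
On the other hand,
$$F_t=\pi c\sqrt a,\qquad F_{aa}=\frac c{\sqrt a}-\frac{ch}{4a^{3/2}}.$$
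Since $n\ge1$, $F_a>0$ and $0<ch<1$, we obtain
$$n\pi F_a-F_t+F^2F_{aa}\ \ge\ \frac{\pi ch}{2\sqrt a}-\frac{c^3h^3}{4\sqrt a}\ >\ 0 .$$
This is a contradiction. ∎

For any $E\subset D_t$, either $E$ or $D_t\setminus E$ is minor, and the two have the same relative perimeter. So for $\varepsilon/\pi<t\le T$,
$$P(E;D_t)\ge c(\pi t-\varepsilon)\min(|E|,|D_t\setminus E|)^{1/2}\quad\text{for all }E\subset D_t.\tag{5}$$

## 4. Length bounds and compactness

**Lemma 2.** *Let $D$ be a smooth bounded domain and $\mu>0$. Suppose that $P(E;D)\ge\mu\min(|E|,|D\setminus E|)^{1/2}$ for all $E\subset D$. Then, for each component $\Gamma$ of $\partial D$ and each $r>0$,*
$$\operatorname{diam}D\le\frac{\sqrt{8|D|}}{\mu},\qquad M_r(\Gamma)\le2+\frac{32|D|}{\mu^2r^2}.$$

**Proof.** In any Cartesian coordinates $(x,y)$, put $v(s)=|D\cap\{x<s\}|$. For almost every $s$,
$$v'(s)=P(\{x<s\};D)\ge\mu\min(v,|D|-v)^{1/2}.$$
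Integrating, the projection of $D$ to the $x$-axis has length at most $4\sqrt{|D|/2}/\mu$. This proves the diameter bound.

Now let $S=\{|x|<r/2\}$. Each crossing of $S$ by $\Gamma$ borders a component $W$ of $D\cap S$ along its whole length, so this $W$ meets $\{x=0\}$. The crossings are disjoint and each separates the two ends of $S$. Among any three, one therefore separates the other two in $S$. So each $W$ borders at most two crossings.

At most one such $W$ has area greater than $|D|/2$. For any other, put $w(s)=|W\cap\{|x|<s\}|$, which is positive for $0<s<r/2$. For almost every such $s$,
$$w'(s)=P(W\cap\{|x|<s\};D)\ge\mu\sqrt{w(s)}.$$
Hence $|W|\ge\mu^2r^2/16$. So there are at most $1+16|D|/(\mu^2r^2)$ such components. ∎

**Corollary 3.** *Fix $s\in(\varepsilon/\pi,T^\pm)$. The curves $\Gamma_s$, for $\Gamma_0\in\mathcal N^\pm(\Sigma_0,\varepsilon)$, lie in a fixed ball and have uniformly bounded length.*

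**Proof.** Choose $T\in(\varepsilon/\pi,s)$. By (5) and Lemma 2, $\operatorname{diam}D_T$ and each $M_r(\Gamma_T)$ are bounded independently of $\Gamma_0$. Since $D_T\supset U_T$, the curves $\Gamma_T$ lie in a fixed ball, and they stay there at later times. Now apply (F3) to $\Gamma_T$ with $\tau=s-T$. ∎

**Lemma 4.** *Let $\Gamma^j_t$ be closed flows on $[s,T_j)$ with extinction times $T_j\to T_\infty>s$. Suppose that the curves $\Gamma^j_s$ lie in a fixed ball and have length at most $L_0$. Then a subsequence converges smoothly, on compact subintervals of $(s,T_\infty)$, to a closed flow with extinction time $T_\infty$.*

**Proof.** Fix $0<\eta<(T_\infty-s)/4$ and take $j$ large. Let $L$ be the length of $\Gamma^j_t$, let $I=\int\kappa^2$, and let $\nabla$ be the arclength derivative. The standard evolution equations are
$$L'=-I,\qquad I'=-2\|\nabla\kappa\|_2^2+\int\kappa^4,\qquad\kappa_t=\nabla^2\kappa+\kappa^3.$$
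Since $LI\ge4\pi^2$, we have
$$\sup\kappa^2\le\frac IL+2I^{1/2}\|\nabla\kappa\|_2\le I^2+2I^{1/2}\|\nabla\kappa\|_2.\tag{6}$$
It follows that $\int\kappa^4\le2I^3+\|\nabla\kappa\|_2^2$, and so $I'+\|\nabla\kappa\|_2^2\le2I^3$.

At some time in $[s,s+\eta]$ we have $I\le\Lambda:=L_0/\eta$. On the following interval of length $\min(\eta,1/(16\Lambda^2))$, we then have $I\le2\Lambda$ and $\int\|\nabla\kappa\|_2^2\,dt\le2\Lambda$. By (6), there is a time $s_j\in[s,s+2\eta]$ at which $\sup|\kappa|$ is bounded independently of $j$.

By the maximum principle, the curvature stays bounded for a further time independent of $j$. The standard derivative estimates [EH] then bound all derivatives of $\kappa$ in the interior of that time interval. Pass to a subsequence along which $s_j$ converges. On some fixed open subinterval of $(s,s+3\eta)$, a further subsequence converges smoothly, after reparametrization, to a flow of immersions $\gamma(\cdot,t):S^1\to\mathbb R^2$ with turning number $\pm1$.

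We claim that these immersions are embeddings. Suppose two branches meet at a point at time $t$. They are tangent, since a transverse crossing would persist in $\Gamma^j_t$. Nearby in space and time they are graphs over a common line. These graphs are ordered, because they are limits of disjoint graphs. By the strong maximum principle, they coincide near that point at time $t$. So the image of $\gamma(\cdot,t)$ is an embedded closed curve, and $\gamma(\cdot,t)$ is a covering of it. The turning number forces the covering to have degree one.

By (F1), smooth convergence continues up to the extinction time of the limit. This time is $T_\infty$, because the enclosed areas converge. Let $\eta\to0$ and take a diagonal subsequence. ∎

**Proof of Theorem C.** Take sequences $\Gamma^j_0\in\mathcal N^\pm$ and $t_j\in J$. After passing to a subsequence, $t_j$ converges and the extinction times converge to some $T_\infty\ge T^\pm$. Apply Corollary 3 and Lemma 4 with $\varepsilon/\pi<s<\min J$. This proves precompactness.

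For sharpness, let $\Sigma_0$ be a circle centred at $0$, and let $0<t_*<\min(\varepsilon/\pi,T^+)$. Choose $\varepsilon'\in(\pi t_*,\varepsilon)$. For $w>0$ and $0\le t\le t_*$, consider the grim reaper arcs
$$x=\frac{\varepsilon'-\pi t}{w}+\frac w\pi\log\cos\frac{\pi y}{w},\qquad|y|<\frac w2,\quad x\ge0.$$
These move by curve shortening flow. The initial arc lies in the rectangle $[0,\varepsilon'/w]\times[-w/2,w/2]$, which has area $\varepsilon'$. For small $w$, some $\Gamma_0\in\mathcal N^+(\Sigma_0,\varepsilon)$ therefore encloses it. Also, for small $w$, the endpoints of the arcs stay inside $\Sigma_t$, and hence inside $\Gamma_t$. By the maximum principle the whole arc stays inside $\Gamma_t$. Thus
$$\operatorname{diam}\Gamma_{t_*}\ge(\varepsilon'-\pi t_*)/w,$$
which is unbounded as $w\to0$. ∎

## 5. Proof of Theorem A

**Existence.** Let $f$ be a Riemann map from the unit disc onto $\Omega$, and put $\Omega^j=f(\{|z|<e^{-1/j}\})$. These are smooth Jordan domains exhausting $\Omega$, with $\overline{\Omega^j}\subset\Omega^{j+1}$. Let $\Gamma^j_t=\partial\Omega^j_t$ be their flows.

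Given $s\in(0,A/2\pi)$, choose $\varepsilon$ and $k$ with
$$A-|\Omega^k|<\varepsilon<\pi s,\qquad|\Omega^k|>2\pi s.\tag{7}$$
For $j>k$ we have $\Gamma^j_0\in\mathcal N^+(\Gamma^k_0,\varepsilon)$, so Corollary 3 applies at time $s$. By Lemma 4 and a diagonal argument as $s\to0$, a subsequence converges smoothly to a closed flow $\Gamma_t=\partial\Omega_t$ on $(0,A/2\pi)$. It satisfies $|\Omega_t|=A-2\pi t$, which gives (b).

The regions $\Omega^j_t$ increase with $j$. Their union is an open set containing $\Omega_t$ and contained in $\overline{\Omega_t}$. Hence
$$\Omega_t=\bigcup_j\Omega^j_t.\tag{8}$$
A compact subset of $\Omega$ lies in some $\Omega^j$, and so in $\Omega^j_t$ for small $t$. This gives (a). Property (1) follows from (a), (b) and (F1).

**Uniqueness.** Let $\tilde\Omega_t$ satisfy (a) and (b), so that $|\tilde\Omega_t|=A-2\pi t$. Fix $j$ and $t$. For all small $s$ we have $\overline{\Omega^j}\subset\tilde\Omega_s$, and hence $\Omega^j_{t-s}\subset\tilde\Omega_t$. Letting $s\to0$ gives $\Omega^j_t\subset\tilde\Omega_t$. By (8), $\Omega_t\subset\tilde\Omega_t$. These are smooth Jordan domains of equal area, so they coincide.

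**Property (2).** Suppose $\operatorname{dist}(x,\partial\Omega)>\rho>\sqrt{2t}$. Then $\overline{B_\rho(x)}$ either lies in some $\Omega^j$ or is disjoint from every $\overline{\Omega^j}$. By (F1) and (8), the disc of radius $\sqrt{\rho^2-2t}$ about $x$ either lies in $\Omega_t$ or is disjoint from it. So $x\notin\Gamma_t$.

**Property (3).** We use the segment argument of [BR, Proposition 2]. Choose coordinates with $p=0$ in which $\Omega$ is locally $\{y<u(x)\}$, where $u(0)=u'(0)=0$.

The function $g=-\log|f^{-1}|$ is positive and harmonic in $\Omega$ near $p$, and it tends to zero at $\partial\Omega$. So it is smooth up to the boundary near $p$, with nonzero gradient by Hopf's lemma. Since $\Gamma^j_0=\{g=1/j\}$, the following holds for some small $\rho>0$ and all large $j$. The set $\Gamma^j_0\cap[-4\rho,4\rho]^2$ is the graph of a function $u_j$ with $|u_j|<\rho/4$ and $|u_j'|<1/4$, and $u_j\to u$ smoothly.

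Let $0\le t<\rho^2/8$. Comparison with circles shows that the segment $[-3\rho,3\rho]\times\{-\rho\}$ stays inside $\Gamma^j_t$, while $[-3\rho,3\rho]\times\{\rho\}$ stays outside. Consider any segment joining these two at an angle of at most $\pi/4$ to the vertical. It meets $\Gamma^j_0$ exactly once and transversally, and it meets $\Gamma^j_t$ at least once. By (F2), it meets $\Gamma^j_t$ exactly once and transversally.

Such segments pass through every point of $[-\rho,\rho]^2$ in each of the allowed directions. So $\Gamma^j_t\cap[-\rho,\rho]^2$ is a single graph $u_j(\cdot,t)$ of slope at most $1$ in absolute value. Local parabolic estimates up to the initial time for $u_t=u_{xx}/(1+u_x^2)$ bound all derivatives of $u_j$ on $[-\rho/2,\rho/2]\times[0,\rho^2/8)$, uniformly in $j$. Letting $j\to\infty$ gives (3).

**Property (4).** Fix $s$, and choose $\varepsilon,k$ as in (7). For large $n$ we have $\overline{\Omega^k}\subset\Omega^{(n)}$ and $|\Omega^{(n)}|-|\Omega^k|<\varepsilon$. So all sufficiently late curves in the exhaustion of $\Omega^{(n)}$ belong to $\mathcal N^+(\Gamma^k_0,\varepsilon)$. The bounds of Corollary 3 therefore pass to $\partial\Omega^{(n)}_s$, uniformly in $n$.

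By Lemma 4, every subsequence of these flows has a further subsequence converging to a closed flow $\partial\tilde\Omega_t$ on $(0,A/2\pi)$, with $|\tilde\Omega_t|=A-2\pi t$. For each $j$ we have $\Omega^j_t\subset\Omega^{(n)}_t$ when $n$ is large. Hence $\Omega_t\subset\tilde\Omega_t$, and equality of areas gives $\tilde\Omega_t=\Omega_t$. So the whole sequence converges. ∎

## 6. Proof of Theorem B

The set $\Gamma_0\cup\{\infty\}$ is a Jordan curve in the sphere. So $\mathbb R^2\setminus\Gamma_0$ has two components, both simply connected, and at most one has finite area. If one does, properties (2) and (3) of Theorem A give the required flow.

Conversely, let $\tilde\Gamma_t=\partial\tilde\Omega_t$ be a closed flow converging locally smoothly to $\Gamma_0$. By (F1), $|\tilde\Omega_t|=\tilde A-2\pi t$ for some finite $\tilde A$.

A compact connected subset of $\mathbb R^2\setminus\Gamma_0$ is either enclosed for all small $t$, or disjoint from $\tilde\Omega_t$ for all small $t$. Which alternative holds depends only on the component containing it. The two components give opposite alternatives, because $\tilde\Gamma_t$ is a single graph near a point of $\Gamma_0$. So one component $\Omega$ satisfies (a), and in particular $|\Omega|\le\tilde A<\infty$. By the uniqueness in Theorem A, it remains to show that $\tilde A=|\Omega|$.

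Suppose that $\tilde A=|\Omega|+3\eta$ with $\eta>0$. Put $t_*=\eta/2\pi$, and take any $R$ with $\pi R^2>\tilde A$. By Carathéodory's theorem and boundary regularity of the Riemann map, $\overline\Omega$ is diffeomorphic to a closed half-plane. The image of a large semicircle is an arc $\beta\subset\overline\Omega\setminus\overline{B_{R+1}(0)}$ with two properties:

* it meets $\Gamma_0$ only at its endpoints, and does so transversally;
* the compact arc $\sigma\subset\Gamma_0$ between those endpoints contains $\Gamma_0\cap\overline{B_{R+1}(0)}$.

Take $s<t_*$ small. By locally smooth convergence, slightly lengthening or shortening the ends of $\beta$ gives a crosscut $\beta_s$ of $\tilde\Omega_s$. One of the two arcs of $\tilde\Gamma_s$ between its endpoints, say $\sigma_s$, is smoothly close to $\sigma$ and contains $\tilde\Gamma_s\cap\overline{B_R(0)}$.

As $s\to0$, the area enclosed by $\beta_s\cup\sigma_s$ tends to the area enclosed by $\beta\cup\sigma$, which is at most $|\Omega|$. So for small $s$, the other component $H$ of $\tilde\Omega_s\setminus\beta_s$ has area greater than $2\eta$. Its boundary misses $\overline{B_R(0)}$, and $|H|<\pi R^2$. Hence $H\cap\overline{B_R(0)}=\emptyset$.

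Choose a smooth Jordan domain of area at least $2\eta$ compactly contained in $H$, and flow it from time $s$. At time $t_*$ it is still nonempty. By (F1), it then lies in $\tilde\Omega_{t_*}$ and outside the disc of radius $\sqrt{R^2-2t_*}$ about $0$. Since $R$ is arbitrarily large, $\tilde\Omega_{t_*}$ is unbounded. This is a contradiction. ∎

## 7. Proof of Theorem D

The case of a single point is trivial. Otherwise, a Riemann map onto $(\mathbb R^2\cup\{\infty\})\setminus\hat K$ gives smooth Jordan domains $G^j$ with $\overline{G^{j+1}}\subset G^j$ and $\bigcap G^j=\hat K$. Let $O_i^j$ exhaust $O_i$ as in Section 5. The smooth compact regions
$$K^j=\overline{G^j}\setminus\bigcup_{i\le j}O_i^j$$
decrease to $K$.

We use the standard description of the planar level set flow ([La, §8], [LL, §2]): $K_t$ is the intersection of the regions obtained by flowing the boundary curves of the $K^j$. With (8), this gives
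$$K_t=\Big(\bigcap_j\overline{G^j_t}\Big)\setminus\bigcup_{i:\,|O_i|>2\pi t}(O_i)_t.$$
The union is finite, since $\sum|O_i|<\infty$. If $t>\hat T$, then $G^j_t$ is empty for large $j$, so $K_t=\emptyset$.

For $0<s<\hat T$, choose $k$ with $\varepsilon:=|G^k|-|\hat K|<\pi s$. Then $\partial G^j\in\mathcal N^-(\partial G^k,\varepsilon)$ for $j>k$, and the corresponding $T^-$ equals $\hat T$. By Corollary 3, Lemma 4 and a diagonal argument, a subsequence of $\partial G^j_t$ converges smoothly to a closed flow $\partial G_t$ on $(0,\hat T)$. It satisfies $|G_t|=|\hat K|-2\pi t$. By monotonicity, $\bigcap_j\overline{G^j_t}=\overline{G_t}$. This proves the formula for $K_t$.

By (F1) and (8), the regions $(O_i)_t$ are pairwise disjoint subsets of $G_t$. By the strong maximum principle, if two of the curves $\partial G_t$, $\partial(O_i)_t$ touch at a positive time, then they coincide at that time. Two disjoint Jordan domains cannot have the same boundary. Also, $(O_i)_t=G_t$ holds exactly when $|O_i|=|\hat K|$, that is, when $|K|=0$ and $O_i$ is the only bounded complementary component. In that case $K_t=\partial G_t$. In every other case the curves are pairwise disjoint, and $K_t$ is the closure of the smooth domain they bound. ∎

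## References

[AB] B. Andrews and P. Bryan, *A comparison theorem for the isoperimetric profile under curve-shortening flow*, Comm. Anal. Geom. 19 (2011), 503–539.

[An] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988), 79–96; and *Parabolic equations for curves on surfaces II*, Ann. of Math. 133 (1991), 171–215.

[BBF] T. Bourni, N. Burns and M. Flook, *Compact mean curvature flows from non-compact initial data*, arXiv:2610.12817.

[BR] T. Bourni and M. Reiris, *Compact curve shortening flow solutions out of non compact curves*, arXiv:2303.17385.

[CZ] K.-S. Chou and X.-P. Zhu, *Shortening complete plane curves*, J. Differential Geom. 50 (1998), 471–504.

[EH] K. Ecker and G. Huisken, *Interior estimates for hypersurfaces moving by mean curvature*, Invent. Math. 105 (1991), 547–569.

[GH] M. Gage and R. Hamilton, *The heat equation shrinking convex plane curves*, J. Differential Geom. 23 (1986), 69–96.

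[GMT] E. Gonzalez, U. Massari and I. Tamanini, *On the regularity of boundaries of sets minimizing perimeter with a volume constraint*, Indiana Univ. Math. J. 32 (1983), 25–37.

[Gra] M. Grayson, *The heat equation shrinks embedded plane curves to round points*, J. Differential Geom. 26 (1987), 285–314.

[Grü] M. Grüter, *Boundary regularity for solutions of a partitioning problem*, Arch. Rational Mech. Anal. 97 (1987), 261–270.

[Ha] R. Hamilton, *Isoperimetric estimates for the curve shrinking flow in the plane*, in Modern Methods in Complex Analysis, Ann. of Math. Stud. 137 (1995), 201–222.

[Il] T. Ilmanen, *Generalized flow of sets by mean curvature on a manifold*, Indiana Univ. Math. J. 41 (1992), 671–705.

[La] J. Lauer, *A new length estimate for curve shortening flow and low regularity initial data*, Geom. Funct. Anal. 23 (2013), 1934–1961. Numbering follows arXiv:1102.5110.

[LL] C. Lam and J. Lauer, *The level-set flow of the topologist's sine curve is smooth*, arXiv:1601.02442.

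[Pe] L. T. Peachey, *Non-uniqueness of curve shortening flow*, arXiv:2205.03442.

[ST1] A. Sobnack and P. M. Topping, *Delayed parabolic regularity for curve shortening flow*, arXiv:2408.04049.

[ST2] A. Sobnack and P. M. Topping, *The Harnack inequality without convexity for curve shortening flow*, arXiv:2601.13767.
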